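\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\BB}{\mathbf B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\eps}{\epsilon}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Hopf}{\operatorname{Hopf}}
\newcommand{\area}{\operatorname{area}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Generic Finiteness]{Generic Finiteness for Plateau's Problem in Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A generic smooth closed curve in $\RR^n$, $n\ge3$, bounds only finitely many oriented minimal surfaces of each genus. The curve may have several components, and the surfaces may be unstable, self-intersecting, and branched. For disks, this is a theorem of B\"ohme and Tromba. The main step is to show that, for generic curves, handles cannot shrink away at self-intersections or at branch points.
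\end{abstract}

\maketitle

\section{Introduction}

The main result of this paper is the following.

\begin{theorem}\label{main}
Let $n\ge3$ and $\gamma\ge0$, and let $M$ be a finite disjoint union of circles. There is an open dense set of smooth embeddings $\Gamma:M\to\RR^n$, each of which bounds only finitely many oriented minimal surfaces of genus at most $\gamma$. Hence a Baire generic $\Gamma$ bounds only finitely many of each genus.
\end{theorem}

An oriented {\bf minimal surface bounded by $\Gamma$} is a continuous map $F:\Sigma\to\RR^n$ such that $\Sigma$ is a compact bordered Riemann surface with no closed components, $F$ is harmonic and weakly conformal in the interior, and $F|_{\partial\Sigma}=\Gamma\circ u$ for a homeomorphism $u:\partial\Sigma\to M$. Surfaces that differ by a holomorphic change of parameter are identified. The genus of a disconnected surface is the sum of the genera of its components. All surfaces in this paper are oriented.

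For disks, Theorem~\ref{main} is the generic finiteness theorem of B\"ohme and Tromba~\cite{BT}. Tomi and Tromba~\cite{TT} extended the underlying index theorem to higher genus, and deduced that the surfaces bounded by a generic curve are isolated among those of the same topological type. That does not give finiteness. The moduli space of conformal structures is not compact, so infinitely many surfaces might accumulate at one of simpler topology. Finiteness was known in settings where limits are forced to be embedded, as for embedded surfaces whose boundary lies on a convex surface~\cite{W-space,W-compact}. Area-minimizing surfaces are generically unique~\cite{Morgan}. To my knowledge, the general case has remained open.

We deduce Theorem~\ref{main} from a compactness theorem.

\begin{theorem}\label{compact}
For a dense set of smooth embeddings $\Gamma$, the following holds. Suppose that $\Gamma_i\to\Gamma$ smoothly, and that $F_i$ are minimal surfaces of bounded genus bounded by $\Gamma_i$. Then, after reparametrization, a subsequence converges smoothly to a minimal surface bounded by $\Gamma$ that has no nonzero Jacobi field vanishing on the boundary.
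\end{theorem}

The starting point is White's work on generic transversality~\cite{W-generic}. We borrow from it the notion of strong transversality and the idea, based on a theorem of Lax~\cite{Lax}, of prescribing jets of Jacobi fields at finitely many points. For $n\ge5$, transversality makes the limit surface embedded, and Allard's theorems finish the proof. For $n=3$ and $n=4$, self-intersections survive perturbation, and for $n=3$ so do branch points. White disposes of double points of area-minimizing surfaces by an angle condition that comes from minimization. Here there is no such condition, and a tiny surface of any genus might be hidden at a crossing. The next theorem takes the place of the angle condition.

\begin{theorem}\label{null-planes}
For almost every triple of planes in $\RR^3$, there is no connected, oriented, complete, branched minimal surface of finite total curvature, of any genus, that has exactly three ends, all embedded and with the given tangent planes. The same is true for two ends and almost every pair of planes in $\RR^4$.
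\end{theorem}

The reason is that such a surface has a nonzero dipole moment, and the dipole moment annihilates every first order change of the planes that the surface can follow (\S\ref{ends}).

Orientability is used in \S\ref{ends}, and I do not know whether Theorem~\ref{main} holds for nonorientable surfaces when $n=3$ or $4$. The proof gives no bound on the genus of the surfaces bounded by $\Gamma$, and it does not address generic regularity in dimensions above two.

\section{Notation}\label{notation}

Let $\Cc$ be the space of smooth embeddings $M\to\RR^n$, and let $F$ be a minimal surface bounded by $\Gamma\in\Cc$. The following facts are classical; see~\cite[Chapter~2]{DHT}.

The map $F$ is smooth up to the boundary. In a holomorphic coordinate centered at any point, $F_z$ is $z^m$ times a smooth nonvanishing function. If $m>0$, the point is a branch point of {\bf order} $m$. At the boundary $m$ is even, because $u$ is monotone. Thus the oriented tangent plane $P(z)$ extends smoothly to all of $\Sigma$. This Gauss map is holomorphic when the Grassmannian is viewed as a complex quadric, and its area density is a constant times $|A|^2$, where $A$ is the second fundamental form. We write $\Pi(z)$ for orthogonal projection onto $P(z)^\perp$, $\eta$ for a conormal along $\partial\Sigma$, and, if $n=3$, $\nu$ for the unit normal.

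Let $\mu_F$ be the image under $F$ of the measure $|A|^2\,d\!\area$, plus a unit mass for each branch point. The Gauss--Bonnet formula bounds $\mu_F(\RR^n)$ in terms of the genus and the total curvature $\kappa(\Gamma)$. By the extended monotonicity formula~\cite{EWW},
\begin{equation}\label{area}
\area\big(F|_{F^{-1}\BB(x,r)}\big)\le\tfrac12\kappa(\Gamma)\,r^2\qquad\text{for all $x$ and $r$.}
\end{equation}

We use the standard small curvature estimate (cf.~\cite{CS,W-compact}). There is an $\eps_0\in(0,1)$ with the following property. Suppose that $\mu_F(\BB(x,r))<\eps_0$, and that the boundary in $\BB(x,r)$ is either empty or an arc that is smoothly close to a segment after dilation by $1/r$. Then
\begin{equation}\label{small}
r^{j+1}|\nabla^jA|\le C_j\quad(j\ge0)\qquad\text{over $\BB(x,r/2)$.}
\end{equation}
(Otherwise, rescaling at a point of nearly maximal weighted curvature gives a surface with $|A|=1$ at a point and $|A|\le2$ nearby. By elliptic estimates, that surface has a definite amount of total curvature.) By~\eqref{small} with $j=0,1$, if $F(z)\in\BB(x,r/4)$, then
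\begin{equation}\label{interp}
(r|A(z)|)^4\le C\int_\Delta|A|^2,
\end{equation}
where $\Delta$ is the intrinsic disk of radius $r/4$ about $z$.

\section{Null Sets}

\begin{lemma}\label{sard}
Let $X$ be a separable Hilbert manifold, $O\subset\RR^k$ an open set, and $\Phi$ a smooth map from $X\times O$ to a Hilbert space. Suppose that at every zero of $\Phi$, the derivative $D\Phi$ has finite-dimensional kernel and closed range. Let $Z$ be the set of zeros at which $\ker D\Phi$ does not project onto $\RR^k$. Then the projection of $Z$ to $\RR^k$ has measure zero.
\end{lemma}

\begin{proof}
Let $Z_d\subset Z$ be the set where $\dim\ker D\Phi=d$. Let $a\in Z_d$, and let $Q$ be orthogonal projection onto the range of $D\Phi(a)$. Near $a$, the map $Q\Phi$ is a submersion, so its zero set is a smooth $d$-manifold $N$ containing all nearby zeros of $\Phi$. If $b\in Z_d\cap N$, then $\Tan_bN$ contains $\ker D\Phi(b)$, and hence equals it. Thus $b$ is a critical point of the projection $N\to\RR^k$. Countably many such $N$ cover $Z$, so Sard's theorem applies.
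\end{proof}

The next lemma is the usual Fubini argument for prevalence~\cite{HSY}.

\begin{lemma}\label{fubini}
For $i=1,2,\dots$, let $\psi_i\in C^\infty(M,\RR^n)$, and let $B_i\subset\Cc$ be an analytic (Suslin) set that meets every line parallel to $\psi_i$ in a set of measure zero. Then $\bigcup_iB_i$ has empty interior.
\end{lemma}

\begin{proof}
Given an open set $U\subset\Cc$ and $\Gamma\in U$, choose $c_i>0$ so small that $\Gamma+\sum c_is_i\psi_i$ converges to a point of $U$ for all $s_i\in[0,1]$. Let the $s_i$ be independent and uniformly distributed. Analytic sets are universally measurable, so by Fubini's theorem the sum lies in each $B_i$ with probability zero.
\end{proof}

\section{The Jacobi Operator}

Let $F$ be a branched minimal surface, and let $h$ be a smooth metric in its conformal class. For sections $W$ of the normal bundle, define
\[
JW=\Delta_h^\perp W+BW,\qquad \langle BW,W'\rangle=\langle (dW)^\top,(dW')^\top\rangle_h .
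\]
Since $(dW)^\top=(I-\Pi)(d\Pi)W$, the operator $J$ has smooth coefficients on all of $\Sigma$. It is self-adjoint and elliptic, and it has the unique continuation property. Away from the branch points it is a positive multiple of the usual Jacobi operator. We call solutions of $JW=0$ {\bf Jacobi fields}.

Write $\Hopf(F)$ for the trace-free part, with respect to $h$, of the induced metric.

\begin{lemma}\label{jacobi}
Let $F_s$ be a smooth family of $C^4$ maps with $F_0=F$. Suppose that $F_s$ is harmonic for a smooth family of metrics $h_s$, and that $\Hopf(F_s)=O(s^2)$ in $C^1_{\rm loc}$. If $V=(d/ds)_{s=0}F_s$, then $W=\Pi V$ is a Jacobi field.
\end{lemma}

\begin{proof}
Away from the branch points, the induced metric of $F_s$ is conformal to $h_s+O(s^2)$. Hence the mean curvature is $O(s^2)$, and so $JW=0$ there. By continuity, $JW=0$ everywhere.
\end{proof}

\section{Complete Surfaces with Few Ends}\label{ends}

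In this section, $X:S\setminus\{p_1,\dots,p_k\}\to\RR^n$ is a complete branched minimal surface of finite total curvature, where $S$ is a closed connected Riemann surface. Thus $\partial X$ is meromorphic on $S$~\cite{CO}. The end $p_j$ has {\bf multiplicity} $m$ if $\partial X$ has a pole of order $m+1$ there. Let $P_j$ be its oriented tangent plane, with unit normal $\nu_j$ if $n=3$.

At an end of multiplicity one, in a holomorphic coordinate $w$,
\[
X=\operatorname{Re}(a_j/w)+c_j\log|w|+O(1).
\]
Conformality gives $c_j\perp P_j$, and the residue theorem gives $\sum c_j=0$. Suppose that all ends have multiplicity one and that the spaces $P_j^\perp$ are linearly independent. Then every $c_j$ vanishes, and we may put the origin on all the asymptotic affine planes. The end $p_j$ is then the graph over $P_j$ of a function
\begin{equation}\label{dipole}
f_j(y)=\frac{D_jy}{|y|^2}+O(|y|^{-2}),
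\end{equation}
with the corresponding estimates for derivatives. The linear map $D_j:P_j\to P_j^\perp$ is the {\bf dipole} of the end. If $n=3$, we write $D_jy=\langle d_j,y\rangle\nu_j$ with $d_j\in P_j$.

We need two integral identities.

\begin{lemma}\label{identities}
\begin{enumerate}[\upshape(1)]
\item Let $v$ be a complex harmonic function on $S$ whose only singularities have the form $v=1/w+O(1)$. Then
\[
\int_S|v_{\bar w}|^2=-\pi\sum \bar v_w,
\]
where the sum is over the singular points.
\item Suppose that $n=3$, that the ends are as in~\eqref{dipole}, and that $b\in\RR^3$ and $c\in\RR$ satisfy $\langle b,\nu_j\rangle=c$ for all $j$. Then
\[
\int(\langle b,\nu\rangle-c)^2\,d\!\area=2\pi c\sum_j\langle b,d_j\rangle .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $\partial\bar v$ is holomorphic on $S$, and $d(v\,\partial\bar v)=\bar\partial v\wedge\partial\bar v$. Apply Stokes' theorem.

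(2) Cut off each end at $|y|=R$. Since the coordinates are harmonic, the integral of $I-\nu\otimes\nu$ is $\oint X\otimes\eta$, where $\eta$ is the outward unit conormal. By~\eqref{dipole}, the $j$th boundary curve contributes
\[
\pi R^2(I-\nu_j\otimes\nu_j)+\pi(\nu_j\otimes d_j-d_j\otimes\nu_j)+o(1).
\]
Taking the symmetric part and the trace gives
\[
\int\nu\otimes\nu=\pi R^2\sum\nu_j\otimes\nu_j+o(1),\qquad \int1=k\pi R^2+o(1).
\]
Since the surface is oriented,
\[
\int\nu=\frac12\oint X\times dX=\pi R^2\sum\nu_j-\pi\sum d_j+o(1).
\]
Now expand the square. The terms in $R^2$ add up to $\pi R^2\sum(\langle b,\nu_j\rangle-c)^2=0$.
\end{proof}

Part~(2) of the next lemma is a branched version of a consequence of Schoen's characterization of the catenoid~\cite{Schoen}.

\begin{lemma}\label{flat}
The image of $X$ is a plane in each of the following cases:
\begin{enumerate}[\upshape(1)]
\item $X$ has one end, of multiplicity one, or of multiplicity two with $n=3$;
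\item $n=3$, $X$ has two ends, both of multiplicity one, and $\nu_1\ne-\nu_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A meromorphic form on $S$ cannot have exactly one pole if that pole is simple. If the multiplicity is one, it follows that the coordinates normal to $P_1$ are constant.

Suppose that the multiplicity is two. Choose coordinates so that $v=x_1+ix_2$ is asymptotic to $w^{-2}$. Conformality says that
\begin{equation}\label{conf}
v_w\,\bar v_w+(x_3)_w^2=0.
\end{equation}
Here $\partial v$ has a triple pole and $\partial x_3$ has at most a double pole. So $\partial\bar v$ has at most a simple pole, and hence none. By~\eqref{conf} again, $\partial x_3$ has at most a simple pole, and hence none. Thus $x_3$ is constant.

(2) If $\nu_1\ne\nu_2$, the normals are independent. Apply Lemma~\ref{identities}(2) with $c=0$ and $b=\nu_1\times\nu_2$. The Gauss map lies in a circle, so it is constant.

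If $\nu_1=\nu_2$, choose coordinates so that $v=1/w+O(1)$ and $x_3=t_j\log|w|+O(1)$ at $p_j$, with $t_j$ real. By~\eqref{conf}, $\bar v_w(p_j)=t_j^2/4\ge0$. By Lemma~\ref{identities}(1), $v$ is meromorphic. By~\eqref{conf}, $x_3$ is constant.
\end{proof}

\begin{definition}
We call $X$ a {\bf core} if all its ends have multiplicity one and either
\begin{enumerate}
\item $n=3$, $k=3$, and $\nu_1,\nu_2,\nu_3$ are linearly independent, or
\item $n=4$, $k=2$, and $P_1,P_2$ are transverse.
\end{enumerate}
\end{definition}

\begin{proposition}\label{nonzero}
The dipoles of a core do not all vanish.
\end{proposition}

\begin{proof}
If $n=3$, choose $b$ with $\langle b,\nu_j\rangle=1$ for $j=1,2,3$. The Gauss map is nonconstant, hence open, so the integral in Lemma~\ref{identities}(2) is positive. Thus $\sum d_j\ne0$.

Let $n=4$, and suppose that $D_1=0$. Write $X=X'+X''$ with $X'\in P_1$ and $X''\in P_2$. Identify $P_1$ conformally with $\CC$, so that $X'$ becomes a complex harmonic function $v$ whose only singularity is $v=1/w+O(1)$ at $p_1$. Since $D_1=0$, we have $X''=O(|w|^2)$ at $p_1$. Conformality of $X$ therefore gives $v_w\bar v_w=O(|w|^{-1})$, so $\bar v_w(p_1)=0$. By Lemma~\ref{identities}(1), $v$ is meromorphic. It has degree one, so $dv(p_2)\ne0$. This says that $D_2\ne0$.
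\end{proof}

Cores lie in countably many finite-dimensional families of harmonic maps, as follows. Fix a closed oriented surface $S$ with marked points $p_j$ and with coordinates $w_j$ about them. Since Teichm\"uller space is finite-dimensional, every conformal structure on the marked surface is equivalent to a member of one of countably many smooth finite-dimensional families $h_\tau$ of metrics for which the $w_j$ are holomorphic. Given $\tau$ and $a=(a_j)$, let $X_{\tau,a}$ be the harmonic map with principal parts $\operatorname{Re}(a_j/w_j)$, normalized to vanish at a fixed point. It depends smoothly on $(\tau,a)$. Let $P(a_j)$ be the plane spanned by the real and imaginary parts of $a_j$. Up to translation, every core solves one of the equations
\begin{equation}\label{core-eq}
\Hopf(X_{\tau,a})=0 .
\end{equation}
(Multiply by a weight that vanishes like $|w_j|^4$ at $p_j$ to make the left side take values in a Hilbert space.)

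\begin{proposition}\label{conormal}
Let $(\dot\tau,\dot a)$ solve the linearization of~\eqref{core-eq} at a core, and let $\dot P_j:P_j\to P_j^\perp$ be the resulting variation of $P(a_j)$. Then
\[
\sum_j\langle D_j,\dot P_j\rangle=0.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{jacobi}, $W=\Pi\dot X$ is a Jacobi field. By dilation invariance, so is $Y=\Pi X$. On the $j$th end,
\[
W=\dot P_jy+O(1),\qquad Y=\frac{2D_jy}{|y|^2}+O(|y|^{-2}),
\]
with the corresponding estimates for derivatives. Green's formula on the surface cut off at $|y|=R$ gives
\[
0=\oint\big(\langle Y,\nabla_\eta W\rangle-\langle W,\nabla_\eta Y\rangle\big)=4\pi\sum_j\langle D_j,\dot P_j\rangle+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{null-planes}]
For almost every choice of planes, a surface as in the theorem would be a core. Apply Lemma~\ref{sard} to the system consisting of~\eqref{core-eq} and the equations $P(a_j)=P_j$, with the planes $P_j$ as the parameter. By Propositions~\ref{nonzero} and~\ref{conormal}, every core belongs to the set $Z$ of that lemma.
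\end{proof}

\section{Generic Transversality}

\begin{definition}
A minimal surface $F$ bounded by $\Gamma$ is {\bf good} if it satisfies the following conditions.
\begin{enumerate}[(G1)]
\item It has no nonzero Jacobi field that vanishes on $\partial\Sigma$.
\item If $n\ge4$, it has no branch points. If $n=3$, every branch point $z$ is an interior point of order one, $d\nu(z)\ne0$, and $z$ is the only preimage of $F(z)$.
\item If $z_1,\dots,z_k$ are distinct interior points with the same image $p$, then the map
\[
c\mapsto(\Pi(z_1)c,\dots,\Pi(z_k)c)
\]
is onto the product of the normal spaces. Here $c$ ranges over $\RR^n$ if $p\notin\Gamma$, and over $\Tan_p\Gamma$ if $p\in\Gamma$.
\item The tangent planes at a triple point ($n=3$) or at a double point ($n=4$) are not the tangent planes at the ends of a core.

Suppose that $n=3$ and that an interior sheet with tangent plane $P_1$ passes through a point $p\in\Gamma$, where the boundary sheet has tangent plane $P_0$. Let $\rho$ be rotation by $\pi$ about $\Tan_p\Gamma$. Then $P_0,P_1,\rho P_1$ have independent normals, and they are not the tangent planes at the ends of a $\rho$-invariant core.
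\end{enumerate}
In (G4), the orientations of the planes are ignored.
\end{definition}

Condition (G3) is strong transversality in the sense of~\cite{W-generic}. If $n\ge5$, it says that $F$ is injective. If $n=4$, it allows only transverse double points away from $\Gamma$. If $n=3$, it allows transverse double curves, transverse triple points, and points where $\Gamma$ crosses one interior sheet transversely. Conclusions like (G1) and (G2) go back to~\cite{BT,TT}.

\begin{theorem}\label{generic}
For a dense set of $\Gamma\in\Cc$, every minimal surface bounded by $\Gamma$ is good.
\end{theorem}

\begin{proof}
{\bf Step 1: The equations.} Fix a compact oriented surface $\Sigma$ and a finite set $Z\subset\Sigma$. Countably many smooth finite-dimensional families of metrics $h_\lambda$ represent all conformal structures on $(\Sigma,Z)$. For $u$ in the Sobolev space $H^{10}(\partial\Sigma,M)$, let $F$ be the $h_\lambda$-harmonic extension of $\Gamma\circ u$. Minimal surfaces satisfy
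\begin{equation}\label{plateau}
\langle\partial_\eta F,\Gamma'\circ u\rangle=0\ \text{ on }\partial\Sigma,\qquad\Hopf(F)=0\ \text{ on }\Sigma.
\end{equation}
To these we adjoin one of the lists of extra equations given in Step~2. The extra equations involve at most finitely many new real unknowns. Working in charts, we obtain countably many smooth systems $\Phi(x,\Gamma)=0$, with $x$ in a separable Hilbert manifold.

The linearization in $u$ of the first equation in~\eqref{plateau}, as a map from $H^{10}$ to $H^9$, is $|\Gamma'\circ u|^2$ times the Dirichlet-to-Neumann operator, plus a compact operator. Thus it is Fredholm, whether or not there are branch points. It follows that $D_x\Phi$ has finite-dimensional kernel and closed range.

Call a solution {\bf obstructed in the direction} $\psi\in C^\infty(M,\RR^n)$ if the linearized system
\begin{equation}\label{linearized}
D_x\Phi\,\dot x+D_\Gamma\Phi\,\psi=0
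\end{equation}
has no solution $\dot x$. Let $\{\psi_i\}$ be a countable dense subset of $C^\infty(M,\RR^n)$. Let $B_i$ be the set of $\Gamma$ for which one of the systems has a solution obstructed in the direction $\psi_i$.

Being obstructed is an equality between the dimensions of two kernels, each of which is upper semicontinuous. So it is a Borel condition, and $B_i$ is analytic. By Lemma~\ref{sard} with $k=1$, $B_i$ meets each line parallel to $\psi_i$ in a null set. By Lemma~\ref{fubini}, the complement of $\bigcup B_i$ is dense.

At a given solution, the unobstructed directions form a closed subspace. If it is proper, it omits some $\psi_i$. It therefore suffices to show that every surface that is not good gives a solution that is obstructed in some direction.

{\bf Step 2: The obstructions.} If~\eqref{linearized} holds, let $V$ be the corresponding variation of $F$. On the boundary, $V=\psi\circ u+(\Gamma'\circ u)\dot u$. By Lemma~\ref{jacobi}, $W=\Pi V$ satisfies
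\begin{equation}\label{dirichlet}
JW=0,\qquad W|_{\partial\Sigma}=\Pi(\psi\circ u).
\end{equation}

Suppose that (G1) fails, and let $W_0$ be a nonzero Jacobi field that vanishes on $\partial\Sigma$. Green's formula gives $\int_{\partial\Sigma}\langle W,\nabla_\eta W_0\rangle=0$. By unique continuation, $\nabla_\eta W_0$ is nonzero on some boundary arc free of branch points. On that arc, $\Pi(\psi\circ u)$ can be any compactly supported normal field. So some direction is obstructed, with no extra equations.

From now on assume (G1), so that $\psi$ determines $W$. We use only directions $\psi$ that vanish near $u(Z\cap\partial\Sigma)$. For these,
\[
V(z)\in\Tan_{F(z)}\Gamma\qquad\text{for }z\in Z\cap\partial\Sigma.
\]
By Theorem~\ref{runge} below, the jets of $W$ at the points of $Z$ can be chosen independently, as follows:
\begin{itemize}
\item At an interior point, the $1$-jet is arbitrary, and the $2$-jets fill a space of dimension at least $5(n-2)$.
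\item At a boundary point, $\nabla_\eta W$ is arbitrary, and the $2$-jets fill a space of dimension at least $2(n-2)$.
\end{itemize}
In each of the remaining cases, we show that~\eqref{linearized} confines these jets to a proper subspace. The set $Z$ consists of the points named.

(a) {\it An interior branch point $z$.} The extra equation is $dF(z)=0$, with linearization $dV(z)=0$. So $W$ has the same $1$-jet at $z$ as $\Pi c$, where $c=V(z)$. These jets form a space of dimension at most $n$, which is less than $3(n-2)$ if $n\ge4$. If $n=3$ and $d\nu(z)=0$, we get the constraint $\nabla W(z)=0$.

(b) {\it A branch point $z$ of order at least two.} This includes all boundary branch points. The extra equations say that the first and second derivatives of $F$ vanish at $z$. So $W$ has the same $2$-jet as $\Pi c$, where $c=V(z)$. If $z$ is interior, then $c$ has $n<5(n-2)$ degrees of freedom. If $z$ is on the boundary, it has $1<2(n-2)$.

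(c) {\it $n=3$, $z$ is an interior branch point, and $F(z)=F(z')$ with $z'\ne z$.} The extra equations are $dF(z)=0$ and $F(z)=F(z')$. Put $c=V(z)=V(z')$. If $z'$ is interior, then $c\in\RR^3$ determines the four numbers $W(z),\nabla W(z),W(z')$. If $z'$ is on the boundary, then $c$ lies in a line and determines the three numbers $W(z),\nabla W(z)$.

These cases cover every failure of (G2).

(d) {\it Failure of (G3).} The extra equations say that the points $z_j$, together with the boundary preimage of $p$ if there is one, have the same image. Then $V$ has the same value $c$ at all of them, and $W(z_j)=\Pi(z_j)c$. This is a nontrivial constraint precisely because (G3) fails.

(e) {\it Failure of (G4), when (G1)--(G3) hold.} Impose the equations in (d), and consider only fields $W$ that vanish at the preimages of $p$. The tangent planes, together with $\Tan_p\Gamma$ in the boundary case, intersect only in $0$. Hence $c=0$. The variation $\dot P_j$ of the $j$th tangent plane is therefore $\nabla W(z_j)$. It is arbitrary at an interior point. In the boundary case, the line $\Tan_p\Gamma$ does not vary, and $\dot P_0$ is an arbitrary rotation of $P_0$ about it.

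Suppose that the planes at an interior point are those of a core. Adjoin the unknowns $(\tau,a)$, equation~\eqref{core-eq}, and the equations saying that the $P(a_j)$ are the tangent planes of $F$. Propositions~\ref{nonzero} and~\ref{conormal} give the nontrivial constraint $\sum\langle D_j,\dot P_j\rangle=0$.

In the boundary case, the normal of $P_1$ is not perpendicular to $\Gamma$, by (G3). So the normals of $P_0,P_1,\rho P_1$ are dependent exactly when the normal of $P_1$ is perpendicular to the conormal of the boundary sheet. If that happens, take it as the extra equation. Its linearization constrains $\dot P_1$.

Finally, suppose that $P_0,P_1,\rho P_1$ are the planes of a $\rho$-invariant core. Adjoin the core as before. By symmetry, the dipole of the third end is $\rho D_1\rho$, and $D_0=\rho D_0\rho$. The latter means that $D_0$ is one of the possible values of $\dot P_0$. Proposition~\ref{conormal} gives
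\[
\langle D_0,\dot P_0\rangle+2\langle D_1,\dot P_1\rangle=0,
\]
which is nontrivial by Proposition~\ref{nonzero}.
\end{proof}

\section{Limits of Minimal Surfaces}

The material in this section is standard; cf.~\cite{CS,W-compact}. A {\bf strip} is a product of two intervals, two opposite sides of which lie in $\partial\Sigma$.

\begin{lemma}\label{convex}
Let $r=|F-q|$. Suppose that on the compact region $\{a\le r\le b\}$, the map $F$ is an immersion, $r|A|\le1/2$, and $r|_{\partial\Sigma}$ has no critical points. Then each component of the region is an annulus or a strip joining $\{r=a\}$ to $\{r=b\}$, or else a disk on which $r$ has an interior minimum.
\end{lemma}

\begin{proof}
The Hessian of $r^2/2$ is the induced metric plus $\langle F-q,A\rangle$, so it is positive definite. All critical points of $r$ are therefore nondegenerate interior minima, and the assertion follows from Morse theory.
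\end{proof}

\begin{lemma}\label{limit}
Let $F_i$ be proper branched minimal surfaces in an open set $U$, with bounded area ratios and with $\mu_{F_i}(U)$ bounded. Suppose that their boundaries are mapped homeomorphically to curves that converge smoothly to an embedded curve $\Gamma$ (possibly empty).

After passing to a subsequence, there is a finite set $E$ such that the $F_i$ converge smoothly, as immersions, over $U\setminus E$. The limit extends across $E$ to a proper branched minimal surface $F$ whose boundary is mapped homeomorphically to $\Gamma$.
\end{lemma}

\begin{proof}
We may assume that the measures $\mu_{F_i}$ converge. Let $E$ be the set of atoms of mass at least $\eps_0$ of the limit measure. Smooth subsequential convergence away from $E$ follows from~\eqref{small}.

Let $p\in E$. The limit has finite total curvature, so $r|A|\to0$ as $r=|F-p|\to0$, by~\eqref{interp}. By Lemma~\ref{convex}, the part of the limit that accumulates at $p$ consists of finitely many annuli and strips. The quadratic area bound and a logarithmic cutoff show that these are conformally punctured disks and punctured half-disks. The map $F$ extends continuously across the punctures, and harmonically across the interior ones. If $p\in\Gamma$, exactly two boundary arcs tend to $p$, so there is exactly one half-disk. The boundary regularity recalled in \S\ref{notation} applies to it.
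\end{proof}

We call the disks and the half-disk through a point $p$ the {\bf sheets} of $F$ at $p$. If $U=\RR^n$ and the limit is unbounded, the same argument at infinity shows that it has finitely many ends, each a punctured disk or half-disk.

\section{Curvature Does Not Concentrate}

Let $F_i$ and $F$ be as in Lemma~\ref{limit}, and let $p\in U$. Passing to a subsequence, we may assume that the images of the measures $|A_i|^2\,d\!\area$ converge. We say that {\bf curvature concentrates} at $p$ if the limit measure has an atom at $p$. Let $m(p)$ be the mass at $p$ of $\lim\mu_{F_i}$.

Call $p$ {\bf admissible} if one of the following holds:
\begin{enumerate}
\item the sheets of $F$ at $p$ are unbranched, and their tangent planes satisfy (G3) and (G4); or
\item $n=3$, $p$ is not on the boundary, and $F$ has at $p$ either just one sheet, with a branch point of order one, or just two sheets, both unbranched and with the same oriented tangent plane.
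\end{enumerate}
Every point of a good surface is admissible. Discarding sheets preserves admissibility.

\begin{proposition}\label{noloss}
Curvature does not concentrate at an admissible point.
\end{proposition}

\begin{proof}
We treat surfaces without boundary first, and then surfaces with boundary. In each case we use induction on the integer part of $m/\eps_0$, where $m=m(p)$. If $m<\eps_0$, the convergence is smooth near $p$.

Fix a constant $\beta\ll\eps_0$. Restrict to a ball $\BB(p,\delta)$, with $\delta<1$ so small that the ball contains no other point of $E$, that $F$ consists there of its sheets at $p$, and that these have total curvature $\int|A|^2<\beta/4$. It suffices to treat the components of $F_i$ in this ball separately, so we assume that $F_i$ is connected and that $m\ge\eps_0$. If the limit is a single unbranched sheet, then the convergence is smooth by Allard's interior or boundary theorem~\cite{Al1,Al2}. Thus we may assume that boundary is present only if $n=3$.

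{\bf Step 1: Choice of scale.} Consider closed balls $\overline\BB(q,\eps)$, centered on the boundary curve if there is one, such that
\begin{equation}\label{outside}
\mu_{F_i}\big(\BB(p,\delta)\setminus\overline\BB(q,\eps)\big)\le\beta .
\end{equation}
Choose such a ball $\overline\BB(q_i,\eps_i)$ so that no ball of radius $\eps_i/2$ satisfies~\eqref{outside}. This is possible unless there are such balls of arbitrarily small radius. In that exceptional case, choose $\eps_i<i^{-2}$ so small that $\int|A_i|^2<1/i$ over $\BB(q_i,i\eps_i)$. In either case, $q_i\to p$ and $\eps_i\to0$.

Let $r=|F_i-q_i|$. By~\eqref{interp}, $r|A_i|\le C\beta^{1/4}$ on the region $\{2\eps_i\le r\le\delta/2\}$, which contains no branch points. Since $F_i$ is connected, Lemma~\ref{convex} shows that this region consists of annuli and at most one strip, one for each sheet of $F$.

{\bf Step 2: The necks.} Fix one of these annuli or the strip, and let $e(a,b)$ be the integral of $|A_i|^2$ over its part where $a<r<b$. By the area bound and the coarea formula, each interval $[t,2t]$ contains a level $t'$ whose Gauss image has length $\ell(t')$ with $\ell(t')^2\le Ce(t,2t)$. For two such levels $a'<b'$, we claim that
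\begin{equation}\label{iso}
e(a',b')\le C\big(\ell(a')^2+\ell(b')^2+b'\big).
\end{equation}

For an annulus, cap off the two Gauss images by disks of area at most $C\ell^2$. The resulting sphere has small area, so the K\"ahler form integrates to zero over it. Since the Gauss map is holomorphic, \eqref{iso} follows.

For the strip, let $T$ be the unit tangent to the boundary curve at $q_i$. Along the boundary, $|\langle\nu,T\rangle|\le Cr$. Because $r|A_i|$ is small, $\nu$ stays away from $\pm T$ on the whole strip. There the area form of the sphere is $\pm d(\langle\nu,T\rangle\,d\theta)$, where $\theta$ is the longitude about $T$. Apply Stokes' theorem. The two boundary arcs contribute at most $Cb'$, since $|d\theta|\le C/r$. A level curve $\{r=t'\}$ contributes at most $C\ell(t')(\ell(t')+t')$. This proves~\eqref{iso}.

By~\eqref{iso}, $e(2a,b/2)\le C\big(e(a,2a)+e(b/2,b)+b\big)$. Hence
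\[
e(2a,b/2)\le\vartheta\,e(a,b)+b
\]
for a constant $\vartheta<1$. Iterating $k$ times gives $e(t,2t)\le\vartheta^k\beta+C2^kt$. Take $2^k$ to be a small constant times $\min(t/\eps_i,\sqrt{\delta/t})$. Then, for some $\alpha>0$,
\[
e(t,2t)\le C\big((\eps_i/t)^\alpha+(t/\delta)^\alpha\big).
\]
The part of the neck where $t\le r\le2t$ has intrinsic diameter at most $Ct$. By~\eqref{interp}, the oscillation of the Gauss map on it is at most $Ce(t/2,4t)^{1/4}$. Summing over dyadic $t$, we conclude:
\begin{equation}\label{neck}
\parbox{.84\textwidth}{On the part of each neck where $R\eps_i\le r\le\delta/R$, the total curvature and the oscillation of the Gauss map tend to $0$ as $R\to\infty$, uniformly in $i$.}
\end{equation}
In the exceptional case of Step~1, this finishes the proof.

{\bf Step 3: The blow-up is flat.} Apply Lemma~\ref{limit} to the surfaces $(F_i-q_i)/\eps_i$. We obtain a complete limit $X$ and a finite exceptional set $E'$. The boundary of $X$, if there is one, is a line. By Step~1 and~\eqref{neck}, $X$ has one end for each sheet of $F$ at $p$, with the same oriented tangent plane. By monotonicity (about boundary points, see~\cite{Al2}), the density of $X$ at infinity is at most that of $F$ at $p$. So the ends have multiplicity one, except that a branched sheet gives an end of multiplicity at most two.

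A component of $X$ without boundary is flat, by Lemma~\ref{flat} and (G4). If a component has boundary, extend it by Schwarz reflection. The extension has either one end, and is a plane, or three ends, and is a $\rho$-invariant core. The latter is excluded by (G4). Thus $X$ is flat.

Consequently, every point of $X$ is admissible. Indeed, in case (1), $X$ consists of planes and at most one half-plane, parallel to the tangent planes at $p$. In case (2), $X$ has constant oriented tangent plane and density at most two.

{\bf Step 4: Induction.} Since $X$ is flat, \eqref{neck} and the choice of $\delta$ show that, for large $i$, all but $\beta/2$ of the measure $\mu_{F_i}$ lies in the union of arbitrarily small rescaled balls about the points of $E'$. In particular, $E'$ is not empty.

If $E'$ has at least two points, then each has mass at most $m-\eps_0$, and so the inductive hypothesis or the case without boundary applies to it. Suppose that $E'$ has one point. If there is no boundary, or if that point lies on the boundary line, then a ball of radius $\eps_i/2$ satisfies~\eqref{outside}, contrary to Step~1. Otherwise the point is an interior point, and the case without boundary applies to it.

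Hence curvature does not concentrate at any point of $E'$. Together with the flatness of $X$ and~\eqref{neck}, this shows that it does not concentrate at $p$.
\end{proof}

\section{Generic Finiteness}

\begin{proof}[Proof of Theorem~\ref{compact}]
Let $\Gamma$ be as in Theorem~\ref{generic}. By \S\ref{notation} and Lemma~\ref{limit}, a subsequence of the $F_i$ converges smoothly, away from a finite set $E$, to a minimal surface $F$ bounded by $\Gamma$. This surface is good.

Let $p\in E$. By Proposition~\ref{noloss}, if $\delta$ is small and $i$ is large, then the Gauss map of $F_i$ has small area over $\BB(p,\delta)$. Let $\Omega_i$ be a component of $F_i$ in that ball.

We claim that $\Omega_i$ corresponds to only one sheet of $F$. The Gauss map sends $\partial\Omega_i$ into small neighborhoods of the tangent planes of the sheets involved, and these planes are distinct. If an interior sheet meets the boundary sheet, we must add a thin band about the circle of normals perpendicular to $\Gamma$; by (G3), this band is far from the normal of the interior sheet. If two sheets were involved, the connected Gauss image of $\Omega_i$ would contain a point at a definite distance from the image of $\partial\Omega_i$. By the monotonicity formula for holomorphic curves, it would have a definite amount of area. This proves the claim.

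If the sheet is unbranched, then $\Omega_i$ converges smoothly to it, by Allard's theorems.

If the sheet is branched, then $n=3$, and by (G2) its Gauss map is a diffeomorphism near the branch point. Shrink $\Omega_i$ so that its Gauss map $\nu_i$ sends $\partial\Omega_i$ diffeomorphically to a fixed small circle in the sphere. Since $\nu_i$ is conformal and has small area, it has degree zero outside the circle and degree one inside. Thus $\nu_i$ is a conformal diffeomorphism from $\Omega_i$ onto a disk. The maps $F_i\circ\nu_i^{-1}$ are harmonic and converge near the circle, so they converge smoothly on the disk.

These local parametrizations patch together to give smooth convergence on $\Sigma$.
\end{proof}

\begin{lemma}\label{unique}
Let $F_i$ and $F_i'$ be minimal surfaces bounded by the same curve $\Gamma_i$, where $\Gamma_i\to\Gamma$. Suppose that both sequences converge, as in the preceding proof, to the same good surface $F$. Then $F_i$ and $F_i'$ are the same surface for large $i$.
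\end{lemma}

\begin{proof}
Outside small disks about the branch points, $F_i'$ is the normal graph over $F_i$ of a field $W_i$ that vanishes on the boundary. It satisfies a linear elliptic equation whose coefficients converge to those of the Jacobi equation of $F$.

On larger disks about the branch points, parametrize both surfaces by their Gauss maps. The support function $\langle F,\nu\rangle$ of a minimal surface satisfies the linear equation $\Delta\sigma+2\sigma=0$ on the sphere, and this is the Jacobi equation in these coordinates. Let $\sigma_i$ be the difference of the two support functions. It satisfies the same equation, and it determines $F_i'-F_i=\sigma_i\nu+\nabla\sigma_i$. On the overlaps, $\sigma_i$ and $\langle W_i,\nu_i\rangle$ agree up to errors that are quadratic in $W_i$ and its derivatives.

Choose slightly smaller domains for $W_i$ and $\sigma_i$ that still overlap and cover $\Sigma$, and let $N_i$ be the sum of their supremum norms on these domains. The edge of each domain is interior to another, so elliptic estimates bound all derivatives of $W_i$ and $\sigma_i$ there by constants times $N_i$. If $N_i\ne0$ for infinitely many $i$, then a subsequence of $(W_i,\sigma_i)/N_i$ converges to a nonzero Jacobi field of $F$ that vanishes on $\partial\Sigma$. This contradicts (G1).
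\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma$ be as in Theorem~\ref{generic}. By Theorem~\ref{compact} and Lemma~\ref{unique}, with $\Gamma_i=\Gamma$, the number $N$ of surfaces of genus at most $\gamma$ bounded by $\Gamma$ is finite.

Suppose that curves $\Gamma_i\to\Gamma$ each bound $N+1$ distinct such surfaces. After passing to a subsequence, all $N+1$ sequences converge, and two have the same limit. This contradicts Lemma~\ref{unique}. Hence every curve near $\Gamma$ bounds at most $N$. The union of these neighborhoods is open and dense in $\Cc$.
\end{proof}

\section{PDE}

It remains to prove the result used in Step~2 of the proof of Theorem~\ref{generic}. It is a boundary version of the Runge-type theorem in~\cite{W-generic}, and the proof is the duality argument of Lax~\cite{Lax}.

\begin{theorem}\label{runge}
Suppose that $F$ satisfies {\rm(G1)} and that $Z\subset\Sigma$ is finite. For each $z\in Z$, let $w_z$ be a Jacobi field defined near $z$, vanishing on $\partial\Sigma$ if $z\in\partial\Sigma$. Then there is a $\psi\in C^\infty(M,\RR^n)$, vanishing near $u(Z\cap\partial\Sigma)$, such that the solution $W$ of~\eqref{dirichlet} has the same $2$-jet as $w_z$ at each $z\in Z$.

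At an interior point, the fields $w_z$ realize all $1$-jets, and their $2$-jets span a space of dimension at least $5(n-2)$. At a boundary point, they realize all values of $\nabla_\eta w_z$, and their $2$-jets span a space of dimension at least $2(n-2)$.
\end{theorem}

\begin{proof}
In each component of $\Sigma$, choose an open boundary arc that stays away from $Z$ and from the branch points. Let $I$ be the union of these arcs. Every smooth normal field with compact support in $I$ has the form $\Pi(\psi\circ u)$, with $\psi$ supported in $u(I)$.

Let $L$ be a linear functional on $2$-jets at $Z$ that annihilates all the corresponding solutions $W$. It suffices to show that $L$ annihilates every collection $w=(w_z)$.

Apply $L$ to the first variable of the Dirichlet Green's function of $J$. The result is a Jacobi field $G$ on $\Sigma\setminus Z$ that vanishes on $\partial\Sigma\setminus Z$, and
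\begin{equation}\label{green}
L(\phi)=\int\langle G,J\phi\rangle
\end{equation}
whenever $\phi$ vanishes on $\partial\Sigma$ and $J\phi$ vanishes near $Z$.

Let $\xi$ be a smooth normal field that vanishes near $Z$ and whose boundary values have compact support in $I$. Solve $J\phi=J\xi$ with $\phi=0$ on $\partial\Sigma$. Then $W=\xi-\phi$ is one of our solutions, so by~\eqref{green} and Green's formula,
\[
0=L(W)=-\int\langle G,J\xi\rangle=\int_I\langle\nabla_\eta G,\xi\rangle ,
\]
where $\eta$ points outward. Thus $G$ has zero Cauchy data on $I$. By unique continuation, $G=0$. If $\chi$ is a cutoff function equal to $1$ near $Z$, then~\eqref{green} gives $L(w)=L(\chi w)=0$.

For the last assertions, trivialize the normal bundle near $z$, and rescale a conformal disk or half-disk of radius $t$ about $z$ to unit size. As $t\to0$, the rescaled operators converge to a multiple of the Laplacian. Solve the Dirichlet problem with boundary values given by a harmonic polynomial of degree at most two. In the case of a half-disk, use only polynomials that vanish on the diameter. The solutions converge smoothly near the origin to the polynomials. These polynomials form spaces of dimensions $5(n-2)$ and $2(n-2)$, respectively, and those of degree at most one realize all the stated $1$-jets. For small $t$, the same is therefore true of the solutions.
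\end{proof}

\begin{thebibliography}{EWW}

\bibitem[Al1]{Al1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem[Al2]{Al2} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. (2) 101 (1975), 418--446.

\bibitem[BT]{BT} R. B\"ohme and A. J. Tromba, \emph{The index theorem for classical minimal surfaces}, Ann. of Math. (2) 113 (1981), 447--499.

\bibitem[CO]{CO} S. S. Chern and R. Osserman, \emph{Complete minimal surfaces in Euclidean $n$-space}, J. Analyse Math. 19 (1967), 15--34.

\bibitem[CS]{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985), 387--394.

\bibitem[DHT]{DHT} U. Dierkes, S. Hildebrandt, and A. J. Tromba, \emph{Regularity of minimal surfaces}, Grundlehren Math. Wiss. 340, Springer, 2010.

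\bibitem[EWW]{EWW} T. Ekholm, B. White, and D. Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. (2) 155 (2002), 209--234.

\bibitem[HSY]{HSY} B. R. Hunt, T. Sauer, and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem[Lax]{Lax} P. D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9 (1956), 747--766.

\bibitem[Mo]{Morgan} F. Morgan, \emph{Almost every curve in $\RR^3$ bounds a unique area minimizing surface}, Invent. Math. 45 (1978), 253--297.

\bibitem[Sc]{Schoen} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. 18 (1983), 791--809.

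\bibitem[TT]{TT} F. Tomi and A. J. Tromba, \emph{The index theorem for minimal surfaces of higher genus}, Mem. Amer. Math. Soc. 117 (1995), no.~560.

\bibitem[W1]{W-space} B. White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987), 567--602.

\bibitem[W2]{W-compact} B. White, \emph{Curvature estimates and compactness theorems in $3$-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987), 243--256.

\bibitem[W3]{W-generic} B. White, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv preprint, 2019.

\end{thebibliography}

\end{document}
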